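\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\sing}{\mathfrak S}

\title[Variance to almost all moduli]{The variance of primes in arithmetic progression to almost all moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hooley conjectured that the variance of the primes up to $x$ among the reduced classes modulo $q$ is asymptotic to $x\log q$. On the generalized Riemann hypothesis, a proof of which was recently announced, we establish this for all but $O(x^{2/3+\eps})$ moduli $q\le x$. The exponent had stood at $3/4$ since 1996. A Montgomery--Hooley formula follows for every set of at least $x^{1+\eps}Q^{-1/2}$ moduli of size $Q$. We also treat thin sequences of moduli, and find the pair correlation of the low zeros of Dirichlet $L$-functions, with support in $(-3/2,3/2)$, for almost every prime modulus.
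\end{abstract}

\maketitle

\section{Introduction}

For $q\le x$, put
\[
V(x,q)=\sum_{\substack{\ell=1\\(\ell,q)=1}}^{q}\bigg(\sum_{\substack{p\le x\\ p\equiv \ell \bmod q}}\log p-\frac{x}{\phi(q)}\bigg)^2 .
\]
Hooley \cite{H2} conjectured that
\begin{equation}\label{hooley}
V(x,q)\sim x\log q .
\end{equation}
This can fail for very small $q$ \cite{FM}, and it is open for a prescribed modulus of size $x^\theta$, $0<\theta<1$. With $\sing$ the singular series for prime pairs, the expected value of $V(x,q)$ is
\[
M(x,q)=x\log x-x-\frac{x^2}{\phi(q)}+2\sum_{h\le x/q}\sing(hq)(x-hq).
\]
Estimates of the following kind are due to Friedlander and Goldston \cite{FG}; we prove the versions stated here in Section \ref{s5}:
\begin{align}
M(x,q)&=x\big(\log q-\kappa(q)\big)+O(x^{1/2+\eps}q^{1/2}),\label{M1}\\
M(x,q)&=x\log q+O\big(x(\log\log x)^{12}\big).\label{M2}
\end{align}
Here $\kappa(q)=\gamma_0+\log 2\pi+\sum_{p\mid q}(\log p)/(p-1)$, and $\gamma_0$ is Euler's constant.

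\emph{We assume the Riemann hypothesis for Dirichlet $L$-functions (GRH) throughout.} A proof of GRH, formalized in Lean, was released by Alp\"oge, working with Claude, in November 2026; see Banks \cite{Ban}. Granted that work, all our results are unconditional.

The Montgomery--Hooley theorem \cite{M1,H1} gives \eqref{hooley} on average over all $q\le Q$. On GRH it is valid for $Q\ge x^{1/2+\eps}$; see \cite{GV}. Br\"udern and Wooley \cite{BW} averaged over the values of a polynomial instead, and Baker and Freiberg \cite{BF} over $[n^c]$ and $[\exp((\log n)^\gamma)]$. Their formulae are unconditional, and are asymptotic for moduli above $x(\log x)^{-A}$. To handle \emph{arbitrary} sets of moduli, one must bound the number of $q$ for which \eqref{hooley} fails. Friedlander and Goldston \cite{FG} showed on GRH that \eqref{hooley} holds for almost all $q\in(Q/2,Q]$ when $Q\ge x^{3/4+\eps}$. The same limit appears in the later work of Goldston and Y\i ld\i r\i m \cite{GY} and Vaughan \cite{V2}; see the account in \cite{Fi}. We go beyond it.

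\begin{theorem}\label{t1}
Let $Q\le x$, and let $\mathcal P$ be an arithmetic progression of $Y$ integers contained in $(Q/2,Q]$. Then
\[
\sum_{q\in\mathcal P}\big(V(x,q)-M(x,q)\big)^2\ll x^{3+\eps}Q^{-1}Y^{1/2}.
\]
In particular, the sum over all $q\in(Q/2,Q]$ is $O(x^{3+\eps}Q^{-1/2})$.
\end{theorem}

Thus \eqref{hooley} holds for almost all members of any such progression with $Y\ge x^{\eps}(x/Q)^2$.

\begin{corollary}\label{c1}
For all but $O(x^{2/3+3\eps})$ moduli $q\le x$ we have
\[
V(x,q)=M(x,q)+O(x^{1-\eps})\quad\text{and}\quad V(x,q)\sim x\log q .
\]
\end{corollary}

\begin{corollary}\label{c2}
Let $Q\le x$. For every set $\mathcal S$ of at least $x^{1+\eps}Q^{-1/2}$ integers in $(Q/2,Q]$,
\[
\sum_{q\in\mathcal S}V(x,q)=|\mathcal S|\,x\big(\log Q+O((\log\log x)^{12})\big).
\]
For prime moduli we have
\begin{align*}
\sum_{p\le Q}V(x,p)\log p={}&xQ\log Q-(1+\gamma_0+\log2\pi)xQ\\
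&+O\big(x^{3/2+\eps}Q^{1/4}+x^{1/2+\eps}Q^{3/2}\big).
\end{align*}
\end{corollary}

For the sequences of \cite{BW} and \cite[Theorem 1]{BF}, which may be far thinner, we reach moduli below a power $x^{1-\delta}$ and treat them one at a time.

\begin{theorem}\label{t2}
Let $F(t)=t^c$ with $c>1$, $c\notin\mathbb N$, or let $F$ be an integer-valued polynomial of degree at least $2$ with positive leading coefficient. Write $f=[F]$. There is $\delta=\delta(F)>0$ such that, if $F(N)\ge x^{1-\delta}$ and $F(2N)\le x$, then
\[
\sum_{N<n\le2N}\big(V(x,f(n))-M(x,f(n))\big)^2\ll Nx^{2-\delta}.
\]
\end{theorem}

Our last theorem concerns zeros. Fix a real even $g\in C_c^\infty(\mathbb R)$ with $\int g^2=1$, such that $G(t)=\int g(u)e^{itu}\,du$ is nonnegative. For a prime $q$ put
\[
\mathcal F_q(\alpha)=\frac1{q\log q}\sum_{\substack{\chi\bmod q\\ \chi\ne\chi_0}}\bigg|\sum_{\gamma}G(\gamma)q^{i\alpha\gamma}\bigg|^2,
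\]
where $\frac12+i\gamma$ runs over the nontrivial zeros of $L(s,\chi)$, with multiplicity.

\begin{theorem}\label{t3}
Let $1\le\lambda<3/2$. There is $\delta>0$ such that the following hold for all but $O(Q^{1-\delta})$ primes $q\le Q$. For each Lipschitz function $\psi$ supported in $[-\lambda,\lambda]$,
\[
\int\mathcal F_q(\alpha)\psi(\alpha)\,d\alpha=\psi(0)+\int\min(|\alpha|,1)\psi(\alpha)\,d\alpha+O\big((\log q)^{-1/2}\big).
\]
When the zeros of the $L(s,\chi)$, $\chi\ne\chi_0$ modulo $q$, are weighted by $G(\gamma)^2$, the proportion that are simple is at least $1-1/(3\lambda^2)-o(1)$.
\end{theorem}

As $\lambda\to3/2$ this bound tends to $23/27$. Montgomery's method \cite{M2} gives $\lambda=1$ for a single modulus. Chandee, Lee, Liu and Radziwi\l\l\ \cite{CLLR} obtained every $\lambda<2$, but only after a smooth average over all moduli.

The difference $V-M$ is essentially a sum of prime pair error terms at the shifts $hq$, $h\le x/q$. Cauchy's inequality in $h$ leads to the bound $x^{7/2+\eps}/Q$ for the mean square, and so to the exponent $3/4$. We keep the sum over $h$ intact. We must then count the linear relations $h\alpha\approx h'\beta$ between two frequencies of the primes. Lemma \ref{l1} shows that each relation forces $\alpha$ and $\beta$ to have a further good denominator in common, and GRH limits the mass of the frequencies with a given denominator. The lemma needs $Y\gg(x/Q)^2$, so the range $x^{1/2}<Q\le x^{2/3}$ remains open.

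\section*{Notation}

The letter $p$ is reserved for primes, $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\mathbb Z$. We take $x$ large and put $\LL=\log x$. The small positive number $\eps$ may change from one occurrence to the next within a proof. Implied constants may depend on $\eps$ and on the fixed objects $F,g,\lambda,\psi,w$. A star restricts a sum to reduced residues. With $c_r(n)=\sum_{b\bmod r}^*e(bn/r)$, we have
\[
\sing(n)=\sum_{r\ge1}\frac{\mu(r)^2c_r(n)}{\phi(r)^2}=\prod_{p\mid n}\frac p{p-1}\prod_{p\nmid n}\Big(1-\frac1{(p-1)^2}\Big).
\]

The weight $w$ is either the indicator function of $(0,1]$ or a fixed real function in $C_c^\infty((0,1))$. The second case is needed only for Theorem \ref{t3}. Put
\[
S(\alpha)=\sum_pw(p/x)(\log p)e(p\alpha),\qquad v(\alpha)=\sum_nw(n/x)e(n\alpha),
\]
so that $v(\alpha)\ll\min(x,\|\alpha\|^{-1})$.

\section{Some lemmas}\label{s2}

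Let $\Phi(t)=t^{-2}\sin^2(\pi t/2)$. Then $\Phi\ge0$, and $\Phi\ge1$ on $[-1,1]$. Its Fourier transform is $\widehat\Phi(\xi)=\frac{\pi^2}{2}\max(1-2|\xi|,0)\le5$. For $L>0$, Poisson summation gives
\begin{equation}\label{poisson}
\sum_{m\in\mathbb Z}\Phi\Big(\frac{m-t}L\Big)e(m\theta)=L\sum_{a\in\mathbb Z}\widehat\Phi\big(L(a-\theta)\big)e\big((\theta-a)t\big).
\end{equation}
If $L\ge1$, this has modulus at most $5L$, and it vanishes unless $\|\theta\|<1/(2L)$.

The first lemma is a counting form of Khintchine's transference principle (see \cite[Chapter V]{Ca}). The use of Poisson summation to prove results of this kind is classical.

\begin{lemma}\label{l1}
Let $H,J\in\mathbb N$, $K=JH$ and $Y\ge125K^2$. For real $\alpha,\beta$, let
\begin{align*}
\mathcal N(\alpha,\beta)&=\#\{1\le h,h'\le H:\ \|h\alpha-h'\beta\|\le1/Y\},\\
P(\alpha,\beta)&=\#\{1\le j\le Y/(2J):\ \|j\alpha\|\le1/(2K),\ \|j\beta\|\le1/(2K)\}.
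\end{align*}
Then $\mathcal N(\alpha,\beta)\le P(\alpha,\beta)$.
\end{lemma}

\begin{proof}
Let $\mathcal T_J$ be the set of nonzero $(h,h',m)\in\mathbb Z^3$ with
\[
|h|\le JH,\qquad |h'|\le JH,\qquad |h\alpha-h'\beta-m|\le J/Y .
\]
Clearly $|\mathcal T_1|\ge2\mathcal N$. Each nonzero triple is a positive multiple of a unique primitive triple. If $\mathcal T_1$ contains the first $n$ multiples of a primitive triple, then $\mathcal T_J$ contains the first $Jn$. Hence $|\mathcal T_J|\ge2J\mathcal N$.

In the other direction, by \eqref{poisson} with $L=J/Y$ and $\theta=0$,
\begin{align*}
|\mathcal T_J|&\le\sum_{h,h',m}\Phi\Big(\frac hK\Big)\Phi\Big(\frac{h'}K\Big)\Phi\Big(\frac{m-h\alpha+h'\beta}{J/Y}\Big)\\
&=\frac JY\sum_{j}\widehat\Phi\Big(\frac{jJ}Y\Big)\sum_h\Phi\Big(\frac hK\Big)e(-hj\alpha)\sum_{h'}\Phi\Big(\frac{h'}K\Big)e(h'j\beta).
\end{align*}
We apply \eqref{poisson} with $L=K$ to the two inner sums. At most $1+2P$ values of $j$ contribute, so
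\[
2J\mathcal N\le125JK^2Y^{-1}(1+2P)\le J(1+2P).
\]
Since $\mathcal N$ and $P$ are integers, the lemma follows.
\end{proof}

The next lemma is essentially known; compare \cite[Lemma 1]{KPP}. For $(b,r)=1$, write
\[
R(b/r,\eta)=S(b/r+\eta)-\frac{\mu(r)}{\phi(r)}v(\eta).
\]

\begin{lemma}\label{l2}
For $r\le2x$ and $0<\xi\le1/2$,
\[
\sideset{}{^*}\sum_{b\bmod r}\int_{-\xi}^{\xi}|R(b/r,\eta)|^2\,d\eta\ll r\xi x\LL^4 .
\]
\end{lemma}

\begin{proof}
By partial summation and Minkowski's inequality, we may replace $w(n/x)$ by a sharp cutoff $n\le u$, where $u\le x$. For $\chi$ modulo $r$ put
\[
a_\chi(n)=\chi(n)(\log n)\mathbf 1_{n\text{ prime}}-\mathbf 1_{\chi=\chi_0},\qquad U_\chi(\eta)=\sum_{n\le u}a_\chi(n)e(n\eta).
\]
Then $R=\phi(r)^{-1}\sum_\chi\chi(b)\tau(\bar\chi)U_\chi(\eta)+O(\LL)$, where the Gauss sums satisfy $|\tau(\bar\chi)|^2\le r$. By orthogonality it suffices to show that $\int_{-\xi}^\xi|U_\chi|^2\ll\xi x\LL^4$. Put $z=1/(2\xi)$. By Gallagher's lemma \cite[Lemma 1]{Ga}, this follows from
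\begin{equation}\label{selberg}
\int_{\mathbb R}\bigg|\sum_{y<n\le y+z,\ 1\le n\le u}a_\chi(n)\bigg|^2dy\ll zx\LL^4 .
\end{equation}

GRH gives
\begin{equation}\label{grh}
\sum_{n\le y}a_\chi(n)\ll x^{1/2}\LL^2\qquad(y\le x).
\end{equation}
This disposes of the $y$ outside $[2z,u-z]$, since those that contribute have measure $O(z)$. For the remaining $y$ we may restore the higher prime powers, at a cost of $O(zx)$ in \eqref{selberg}. By the explicit formula \cite[Chapters 17, 19]{Da}, the inner sum becomes
\[
-\sum_{|\gamma|\le x}\int_y^{y+z}t^{-1/2+i\gamma}\,dt+O(\LL^2).
\]
Each unit interval contains $O(\LL)$ of these ordinates, so
\[
\int_1^x\Big|\sum_{|\gamma|\le x}b_\gamma t^{i\gamma}\Big|^2\frac{dt}t\ll\LL^2\sum_\gamma|b_\gamma|^2 .
\]
By Cauchy's inequality in $t$, the zeros with $|\gamma|\le x/z$ therefore contribute $\ll z^2\cdot(x/z)\LL^3$ to \eqref{selberg}. For the other zeros we evaluate the integral over $t$ and take $b_\gamma=(\frac12+i\gamma)^{-1}$. They contribute $\ll x^2\cdot(z/x)\LL^3$.
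\end{proof}

The following is a variant of \cite[Proposition 3]{FG}.

\begin{lemma}\label{l3}
Let $\Sigma_q(y)=2\sum_{h\le y}(y-h)\sing(hq)$. For $y\ge1$ and $0<\nu\le\frac12-\eps$,
\[
\Sigma_q(y)=\frac{qy^2}{\phi(q)}-y\big(\log y+\kappa(q)-1\big)+O\Big(\nu^{-1}y^{1-\nu}\prod_{p\mid q}(1+4p^{\nu-1})\Big).
\]
\end{lemma}

\begin{proof}
Comparing Euler products, we find that $\sum_h\sing(hq)h^{-s}=\zeta(s)\zeta(s+1)B(s)$, where
\[
B(s)=\prod_{p\mid q}\frac{p(1-p^{-1-s})}{p-1}\prod_{p\nmid q}\Big(1+\frac{p^{1-s}-1}{(p-1)^2}\Big)(1-p^{-1-s}).
\]
For $\Re s\ge-\nu$, the factors with $p\nmid q$ are $1+O(p^{-1-\eps})$. Hence $B$ is holomorphic there and $B(s)\ll\prod_{p\mid q}(1+4p^{\nu-1})$. Direct calculation gives
\[
\zeta(2)B(1)=\frac q{\phi(q)},\qquad B(0)=1,\qquad B'(0)=\sum_{p\mid q}\frac{\log p}{p-1}.
\]
Now
\[
\Sigma_q(y)=\frac1{\pi i}\int_{(2)}\zeta(s)\zeta(s+1)B(s)\frac{y^{s+1}}{s(s+1)}\,ds,
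\]
and we move the contour to $\Re s=-\nu$. The poles at $1$ and $0$ give the main terms, since $\zeta(0)=-\frac12$ and $\zeta'(0)/\zeta(0)=\log2\pi$. On the new line, with $t=\Im s$, the product $\zeta(s)\zeta(s+1)$ is $O(1/|s|)$ for $|t|\le1$. For $|t|\ge1$ it is $O(\nu^{-1}|t|^{1/2+\nu+\eps/2})$, by the functional equation and the Lindel\"of bound. This gives the error term.
\end{proof}

\section{First stage of the proofs}\label{s3}

For $n\ge1$ and $u\ge0$, let
\[
C(n)=\sum_{p'-p=n}w(p/x)w(p'/x)\log p\log p',\qquad W(u)=\int w(t)w(t+u)\,dt .
\]
All three theorems depend on the quantity
\[
D(x,q)=\sum_{h\ge1}\big(C(hq)-x\,\sing(hq)W(hq/x)\big),
\]
in which the terms with $hq\ge x$ vanish. For a positive integer $K\le x^{1/2}$, put
\[
\Psi(\alpha)=\sum_{r\le K}\frac{\mu(r)^2}{\phi(r)^2}\sideset{}{^*}\sum_{b\bmod r}|v(\alpha-b/r)|^2,\qquad\Omega(\alpha)=|S(\alpha)|^2-\Psi(\alpha).
\]
By Parseval's identity,
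\begin{equation}\label{mass}
\int_0^1|\Omega(\alpha)|\,d\alpha\ll x\LL .
\end{equation}
For $1\le n<x$ we have
\[
\int_0^1\Omega(\alpha)e(n\alpha)\,d\alpha=C(n)-\big(xW(n/x)+O(1)\big)\sum_{r\le K}\frac{\mu(r)^2c_r(n)}{\phi(r)^2},
\]
and for $n\ge x$ the integral vanishes. Since $|c_r(n)|\le(r,n)$, the last sum is $\sing(n)+O(x^\eps/K)$. So, for $H\in\mathbb N$ and $q\ge x/H$,
\begin{equation}\label{DZ}
D(x,q)=Z(q)+O(x^{1+\eps}H/K),\qquad Z(q)=\sum_{h=1}^H\int_0^1\Omega(\alpha)e(hq\alpha)\,d\alpha .
\end{equation}
We use this formula to define $Z(q)$ for every $q\in\mathbb Z$.

The only further property of $\Omega$ that we need is that little of its mass lies near the fractions with any one denominator.

\begin{lemma}\label{l4}
For $1\le k\le2x/K$,
\[
\int_{\substack{0\le\alpha\le1\\ \|k\alpha\|\le1/(2K)}}|\Omega(\alpha)|\,d\alpha\ll\frac{x^{1+\eps}}K .
\]
\end{lemma}

\begin{proof}
Put $\xi_0=1/(2kK)$. Modulo $1$, the range of integration consists of the points $\alpha=b/r+\eta$ with $r\mid k$, $(b,r)=1$ and $|\eta|\le\xi_0$. Write $m=\mu(r)v(\eta)/\phi(r)$ and $R=R(b/r,\eta)$. Then
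\[
|\Omega(\alpha)|\le|R|^2+2|mR|+\mathbf 1_{r>K}|m|^2+\Psi^*(\alpha),
\]
where $\Psi^*$ is $\Psi$ with the term $b/r$ omitted, if it is present. We take the four terms in turn.

By Lemma \ref{l2}, the first contributes $\ll\sum_{r\mid k}r\xi_0x\LL^4\ll x^{1+\eps}/K$.

For the second, split $|\eta|\le\xi_0$ into $O(\LL)$ ranges $\xi/2<|\eta|\le\xi$ and one range $|\eta|\le\xi$ with $\xi\le1/x$. On each range $\int|v|^2\ll1/\xi$. By Cauchy's inequality and Lemma \ref{l2},
\[
\sideset{}{^*}\sum_{b\bmod r}\int|mR|\,d\eta\ll\Big(\frac1{\phi(r)\xi}\Big)^{1/2}(r\xi x\LL^4)^{1/2}\ll x^{1/2+\eps}.
\]
The total over the ranges and over $r\mid k$ is $O(x^{1/2+\eps})$. This is acceptable because $K\le x^{1/2}$.

The third term contributes $\ll x\sum_{r\mid k,\,r>K}1/\phi(r)\ll x^{1+\eps}/K$.

For the fourth, write $b/r=a/k$, and let $b'/r'\not\equiv a/k$ with $r'\le K$. Then $\|a/k-b'/r'\|\ge1/(kr')\ge2\xi_0$, so
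\[
v(\alpha-b'/r')\ll\|a/k-b'/r'\|^{-1}.
\]
As $a$ and $b'$ run over all residues modulo $k$ and $r'$, the difference $a/k-b'/r'$ takes each multiple of $1/[k,r']$ modulo $1$ exactly $(k,r')$ times. The contribution of $\Psi^*$ is therefore
\[
\ll\xi_0\sum_{r'\le K}\frac{(k,r')[k,r']^2}{\phi(r')^2}\le\xi_0k^2\sum_{r'\le K}\frac{r'^2}{\phi(r')^2}\ll k\ll\frac xK.\qedhere
\]
\end{proof}

\section{Second stage of the proofs}\label{s4}

Given $H\in\mathbb N$ and $Y$ with $125H^2\le Y\le3x$, we now choose
\[
J=\big[H^{-1}(Y/125)^{1/2}\big],\qquad K=JH .
\]
Then $K\asymp Y^{1/2}$, $K\le x^{1/2}$, and Lemma \ref{l1} applies. We define $\Omega$, $Z$ and $\mathcal N$ with these parameters.

\begin{lemma}\label{l5}
If $d\in\mathbb N$ and $dHY\le3x$, then
\[
\int_0^1\!\!\int_0^1|\Omega(\alpha)\Omega(\beta)|\,\mathcal N(d\alpha,d\beta)\,d\alpha\,d\beta\ll x^{2+\eps}HY^{-1/2}.
\]
\end{lemma}

\begin{proof}
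By Lemma \ref{l1}, the left side is at most
\[
\sum_{j\le Y/(2J)}\bigg(\int_{\substack{0\le\alpha\le1\\ \|jd\alpha\|\le1/(2K)}}|\Omega(\alpha)|\,d\alpha\bigg)^2 .
\]
Here $jd\le dHY/(2K)\le2x/K$, so Lemma \ref{l4} applies. The sum is
\[
\ll\frac YJ\cdot\frac{x^{2+\eps}}{K^2}=\frac{x^{2+\eps}HY}{K^3}\ll x^{2+\eps}HY^{-1/2}.\qedhere
\]
\end{proof}

Let $\rho$ be a nonnegative summable function on $\mathbb Z$, and put $T(\theta)=\sum_q\rho(q)e(q\theta)$. Expanding the square gives
\begin{equation}\label{square}
\sum_q\rho(q)|Z(q)|^2\le\sum_{h,h'\le H}\int_0^1\!\!\int_0^1|\Omega(\alpha)\Omega(\beta)|\,|T(h\alpha-h'\beta)|\,d\alpha\,d\beta .
\end{equation}

\begin{lemma}\label{l6}
Let $Q,\mathcal P,Y$ be as in Theorem \ref{t1}, and let $H=\lceil2x/Q\rceil$. If $Y\ge125H^2$, then
\[
\sum_{q\in\mathcal P}D(x,q)^2\ll x^{2+\eps}HY^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $\mathcal P=\{q_0+dm:1\le m\le Y\}$. Then $dY\le Q$, so $dHY\le3x$. Take $\rho(q_0+dm)=\Phi(m/Y)$ for $m\in\mathbb Z$, and $\rho=0$ elsewhere. By \eqref{poisson}, $|T(\theta)|\le5Y$, and $T(\theta)=0$ unless $\|d\theta\|\le1/Y$. Hence
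\[
\sum_{h,h'\le H}|T(h\alpha-h'\beta)|\le5Y\mathcal N(d\alpha,d\beta).
\]
Now \eqref{square} and Lemma \ref{l5} give $\sum_{q\in\mathcal P}|Z(q)|^2\ll x^{2+\eps}HY^{1/2}$. The error in \eqref{DZ} contributes
\[
\ll Yx^{2+\eps}H^2/K^2\ll x^{2+\eps}H^2\le x^{2+\eps}HY^{1/2}.\qedhere
\]
\end{proof}

\section{Completion of the proofs of Theorems \ref{t1} and \ref{t2}}\label{s5}

In this section $w$ is the indicator function of $(0,1]$, so that $W(u)=\max(1-u,0)$.

The last term in the definition of $M(x,q)$ is $q\Sigma_q(x/q)$. Lemma \ref{l3} with $\nu=\frac12-\eps$ therefore gives \eqref{M1}. For \eqref{M2}, take $\nu=1/\log\LL$. Separating the primes $p\le\LL$ from the rest, we see that
\[
\prod_{p\mid q}(1+4p^{\nu-1})\ll(\log\LL)^{4e},\qquad \kappa(q)\ll\log\LL,
\]
and $4e+1<12$.

Next we expand the square in $V(x,q)$. Two distinct primes that are congruent modulo $q$ are coprime to $q$, so
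\[
V(x,q)=\sum_{\substack{p\le x\\p\nmid q}}(\log p)^2+2\sum_{h\ge1}C(hq)-\frac{2x}{\phi(q)}\sum_{\substack{p\le x\\p\nmid q}}\log p+\frac{x^2}{\phi(q)} .
\]
We evaluate the two sums over $p$ by \eqref{grh} and partial summation. This gives
\begin{equation}\label{VD}
V(x,q)-M(x,q)=2D(x,q)+O(x^{3/2+\eps}/q)\qquad(q\le x).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $H=\lceil2x/Q\rceil$. The required bound is $x^{2+\eps}HY^{1/2}$. If $Y\ge125H^2$, it follows from Lemma \ref{l6} and \eqref{VD}. Indeed the error in \eqref{VD} contributes $\ll x^{1+\eps}H^2Y$, and $HY^{1/2}\ll x$.

Suppose that $Y<125H^2$. By orthogonality and \eqref{grh}, we have Tur\'an's bound $V(x,q)\ll x\LL^4$. Also $M(x,q)\ll x\LL$. The sum in question is then $\ll x^{2+\eps}Y\ll x^{2+\eps}HY^{1/2}$.
\end{proof}

\begin{proof}[Proof of the corollaries]
For Corollary \ref{c1}, discard the $q\le x^{2/3}$. If $Q\ge x^{2/3}$, Theorem \ref{t1} shows that $|V-M|>x^{1-\eps}$ for only $O(x^{1+5\eps/2}Q^{-1/2})$ moduli in $(Q/2,Q]$. We sum over dyadic $Q$ and apply \eqref{M2}.

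For any set $\mathcal S$ of integers in $(Q/2,Q]$, Theorem \ref{t1} and Cauchy's inequality give
\[
\sum_{q\in\mathcal S}|V(x,q)-M(x,q)|\ll|\mathcal S|^{1/2}x^{3/2+\eps/4}Q^{-1/4}.
\]
With \eqref{M2}, this proves the first part of Corollary \ref{c2}. For the second part, apply the same inequality to the primes in each dyadic interval, and sum \eqref{M1} by means of \eqref{grh}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Put $H=\lceil2x/F(N)\rceil$, so that $H\ll x^\delta$. We shall choose $\rho$, with $\rho(q)\ge\#\{N<n\le2N:f(n)=q\}$, and numbers $Y$ and $d_0\ll Y^{1/4}$. They will satisfy $T(\theta)\ll N$ for all $\theta$, and
\begin{equation}\label{weyl}
T(\theta)\ll N^{1-\sigma}\quad\text{unless}\quad\|d\theta\|\le1/Y\text{ for some }1\le d\le d_0,
\end{equation}
where $\sigma=\sigma(F)>0$.

If $F(t)=t^c$, take $\rho(q)=\sum_{N<n\le2N}\Phi(q-n^c)$, $Y=N^{c-1}$ and $d_0=1$. By \eqref{poisson} with $L=1$,
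\[
|T(\theta)|\le5\bigg|\sum_{N<n\le2N}e(\|\theta\|n^c)\bigg| .
\]
By \cite[Lemma 2.2]{Bak}, also stated as \cite[Lemma 3(ii)]{BF}, we have $\sum_{N<n\le2N}e(\beta n^c)\ll N^{1-\sigma}$ whenever $0<\beta<N$ and $\beta F'(N)\ge\frac12$. This gives \eqref{weyl}.

If $F$ is a polynomial of degree $k$, its leading coefficient is $u/k!$ for some $u\in\mathbb N$. Let $\rho$ be the counting function itself, and take $Y=N/k!$ and $d_0=uN^{1/4}$. Choose coprime $a$ and $r\le N$ with $|u\theta/k!-a/r|\le1/(rN)$. If $r\le N^{1/4}$, then $\|ru\theta\|\le1/Y$. Otherwise Weyl's inequality \cite[Lemma 2.4]{V1} gives $T(\theta)\ll N^{1-2^{-k-1}+\eps}$. Again \eqref{weyl} holds.

In both cases $N$ and $Y$ exceed fixed positive powers of $x$, and $d_0HY\le3x$. Also $Y\ge125H^2$ if $\delta$ is small. Combining \eqref{mass}, \eqref{DZ}, \eqref{square}, \eqref{weyl} and Lemma \ref{l5}, we obtain
\[
\sum_{N<n\le2N}D(x,f(n))^2\ll Nx^{2+\eps}\big(H^2N^{-\sigma}+d_0HY^{-1/2}+H^2Y^{-1}\big).
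\]
This is $O(Nx^{2-\delta})$ if $\delta$ is small enough, and \eqref{VD} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t3}}

The passage from primes to zeros follows \cite{M2} and \cite{CLLR}. Let $g$ be supported in $[-A,A]$, and let $\chi\ne\chi_0$ be a character to the prime modulus $q$. For $X\ge1$, Weil's explicit formula \cite[Theorem 12.13]{MV} gives
\begin{equation}\label{weil}
\sum_\gamma G(\gamma)X^{i\gamma}=g(\log X)\log q-\sum_p\frac{\chi(p)\log p}{p^{1/2}}\,g\Big(\log\frac pX\Big)+O(1).
\end{equation}
The error term absorbs the gamma factor, the higher prime powers and the terms involving $\bar\chi$. In the same way,
\begin{equation}\label{count}
\sum_\gamma G(\gamma)^2=\log q+O(1).
\end{equation}

Let $X\le q^\lambda$. Put $x=e^{A+1}X$ and $w(t)=t^{-1/2}g(\log t+A+1)$. Then $w$ is supported in $(0,1/e]$, and $W(0)=1$. The sum over $p$ in \eqref{weil} is $x^{-1/2}\sum_p\chi(p)w(p/x)\log p$. Let $\Pi$ be the sum of its squared modulus over $\chi\ne\chi_0$, divided by $q-1$. By orthogonality and \eqref{grh},
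\[
\Pi=\log x+\frac2x\sum_{h\ge1}C(hq)-\frac x{q-1}\Big(\int w\Big)^2+O(1).
\]
If $x\le q$, this is $\log x+O(1)$.

Suppose that $x>q$. For $u\ge0$ we have $W(u)=\int_0^1W''(t)\max(t-u,0)\,dt$. Since $q$ is prime, Lemma \ref{l3} with $\nu=1/4$ gives
\[
\Sigma_q(y)=\frac{qy^2}{q-1}-y\log y+O(1+y)\qquad(y>0),
\]
the case $y<1$ being trivial. Moreover $\int_0^1tW''(t)\,dt=1$ and $\int_0^1t^2W''(t)\,dt=(\int w)^2$. Hence
\begin{align*}
2\sum_{h\ge1}\sing(hq)W(hq/x)&=\frac qx\int_0^1W''(t)\Sigma_q(tx/q)\,dt\\
&=\frac x{q-1}\Big(\int w\Big)^2-\log\frac xq+O(1).
\end{align*}
In either case, therefore,
\[
\Pi=\log\min(X,q)+O\big(1+|D(x,q)|/x\big).
\]

Now take $X=q^\alpha$. For $0\le\alpha\le A/\log q$, \eqref{weil} gives
\[
\mathcal F_q(\alpha)=g(\alpha\log q)^2\log q+O(1).
\]
For $A/\log q<\alpha\le\lambda$ it gives
\[
\mathcal F_q(\alpha)=\frac{\Pi+O(1+\Pi^{1/2})}{\log q}\Big(1-\frac1q\Big)=\min(\alpha,1)+O\Big(\frac1{(\log q)^{1/2}}+\frac{|D(x,q)|}{x\log q}\Big).
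\]
As $\mathcal F_q$ is even, the first assertion of the theorem holds for every prime $q\in(Q/2,Q]$ such that
\begin{equation}\label{good}
\int_Q^{e^{A+1}Q^\lambda}|D(x,q)|\,\frac{dx}{x^2}\le1 .
\end{equation}
Here we have used that $D(x,q)=0$ for $x\le Q$, by the support of $w$.

Since $\lambda<3/2$, Lemma \ref{l6} applies to the set of all integers in $(Q/2,Q]$, for each $x$ in the range of integration. With Cauchy's inequality it gives
\[
\sum_{Q/2<q\le Q}\frac{|D(x,q)|}x\ll x^{1/2+\eps}Q^{1/4}\ll Q^{1-2\delta}
\]
for some $\delta>0$. Thus \eqref{good} fails for only $O(Q^{1-\delta})$ of these $q$. Summing over dyadic intervals proves the first assertion.

Finally, take $\psi(\alpha)=\lambda^{-1}\max(1-|\alpha|/\lambda,0)$. Its Fourier transform is nonnegative, and equals $1$ at the origin. Let $m_\gamma$ be the multiplicity of the zero $\frac12+i\gamma$. We expand $\mathcal F_q$ and keep only the pairs of equal ordinates, as we may because $G\ge0$. This gives
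\[
\frac1{q\log q}\sum_{\chi\ne\chi_0}\sum_\gamma m_\gamma G(\gamma)^2\le\int\mathcal F_q(\alpha)\psi(\alpha)\,d\alpha=1+\frac1{3\lambda^2}+o(1).
\]
The indicator function of the simple zeros is at least $2-m_\gamma$, so the second assertion follows from \eqref{count}. \qed

\end{document}
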